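\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[left=1in, right=1in, top=1.1in,bottom=1.1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, citecolor=blue, linkcolor=blue}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cb}{\mathcal B}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cg}{\mathcal G}
\newcommand{\cw}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
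\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Equivalence and singularity of laws]
{Equivalence and singularity of laws \\ for fractional rough differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two rough differential equations driven by fractional Brownian motions with the same Hurst parameter $H>1/4$, whose vector fields have constant rank and are bracket generating. We give necessary and sufficient conditions for the laws of the solutions to be equivalent on path space. For $H>1/2$ the equations must define the same metric, and the same drift modulo the directions of the noise. For $H<1/2$ they must also define the same Le Jan--Watanabe connection along these directions. Sufficiency is proved by exchanging the two noises one scale at a time, and necessity by reading the invariants off a single path.
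\end{abstract}

\maketitle

{
\hypersetup{linkcolor=black}
\tableofcontents
}

\section{Introduction}
This introduction has three parts. Section~\ref{sec:background} explains the question and what is known about it. Section~\ref{sec:main-result} presents the answer, the ideas of the proof and some open problems. Section~\ref{sec:notation} fixes the notation.

\subsection{Background}\label{sec:background}

Let $x$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H>1/4$, and let $\bx$ be its canonical rough path \cite{CQ}. For smooth coefficients $b:\R^m\to\R^m$ and $\si:\R^m\to\R^{m\times d}$, the equation
\begin{equation}\label{eq:rde}
\dd y_t=b(y_t)\,\dd t+\si(y_t)\,\dd\bx_t,\qquad y_0=o,\qquad t\in[0,1],
\end{equation}
is solved path by path. We write $P_{b,\si}$ for the law of $y$ on $C([0,1];\R^m)$. The pathwise construction does not tell which features of $(b,\si)$ matter for this law.

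When $H=1/2$ this is settled by converting the Stratonovich integral into an It\^o integral. The law depends only on $a=\si\si^*$ and on the corrected drift. By Girsanov's theorem and the quadratic variation, two elliptic equations have equivalent laws if and only if they have the same matrix $a$. This fact underlies likelihood methods for diffusions. The same conversion shows that the various constructions of Brownian motion on a Riemannian manifold give one and the same process \cite{Hsu}.

For $H\neq1/2$ much is known about the law of $y_t$ at a fixed time, see for instance \cite{CHLT,GOT}. Regarding the comparison of laws on path space, the closest results known to us are the following.

\begin{enumerate}[wide, labelwidth=!, labelindent=0pt, label=\textit{(\roman*)}]
\setlength\itemsep{.1in}

\item
Cass and Lim \cite{CL}, and Song and Tindel \cite{ST} for more general integrands, found the analogue of the It\^o--Stratonovich conversion. For a suitable controlled process $u$, with Gubinelli derivative $u^x$ and Malliavin derivative $\mathbf Du$, it reads
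\begin{equation}\label{eq:conversion}
\int_0^t u\,\dd\bx=\int_0^t u\,\dd^\diamond x+\frac12\int_0^t\mathrm{tr}\,u^x_r\,\dd R(r,r)
+\int_{0<r<s<t}\mathrm{tr}\big(\mathbf D_{r}u_{s}-u^x_{s}\big)\,\dd R(r,s),
\end{equation}
where $R$ is the covariance of $x$ and $\dd^\diamond x$ is the Skorohod differential. If $u=\nabla f(y)\si(y)$, the last term couples $\si(y_r)$ with $\si(y_s)$ for all $r<s$. Thus the role of $a$ is taken by the two-point kernel
\begin{equation}\label{eq:K}
K(z,z')=\si(z)\si(z')^*,
\end{equation}
and \eqref{eq:conversion} does not lead to a martingale problem from which laws could be compared.

\item
Girsanov's theorem for fBm \cite{DU,NO} allows one to change $b$ in the directions of the noise, while $\si$ stays fixed. Criteria for changing the noise itself are available when both laws are Gaussian \cite{BN,Ch,vZ}. In particular, the sum of two independent fBms with parameters $H<H'$ is equivalent to the first one if and only if $H'-H>1/4$.

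\item
Weighted power variations \cite{CNW,LT2} recover $a(y_t)$ from the path $y$, so that equality of the matrices $a$ is a necessary condition for equivalence. It is also known that weighted cubic variations of a scalar fBm with $H<1/2$ converge to integrals of the derivative of the weight \cite{GRV,No}.
\end{enumerate}

\smallskip
These results leave open the first nonlinear case. Let $m=d=2$ and $b=0$, and let $\si(z)$ be the rotation by the angle $z^1$. For $H=1/2$ the solution is a Brownian motion, by L\'evy's theorem. For $H\ne1/2$, is its law equivalent to that of fBm?

\subsection{Main result and strategy}\label{sec:main-result}

Let $E_z$ be the range of $\si(z)$, let $\si_1,\dots,\si_d$ be the columns of $\si$, and set
\begin{equation}\label{eq:Gamma}
a=\si\si^*,\qquad
\Gamma^{ijk}=\sum_{\alpha,\beta=1}^d(\partial_{\si_\alpha}\si^i_\beta)\,\si^j_\alpha\,\si^k_\beta
=\sum_{l=1}^m a^{lj}\big((\partial_l\si)\,\si^*\big)^{ik}.
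\end{equation}
Thus $a$ is the value of $K$ on the diagonal. Since the columns of $a$ span $E$, the tensor $\Gamma$ encodes the first derivatives of $K$ on the diagonal in the directions of $E$. Geometrically, $a$ is a metric on $E$. Given $a$, knowing $\Gamma$ amounts to knowing $\nabla_v$ for $v\in E$, where $\nabla$ is the Le Jan--Watanabe connection of $\si$ \cite{ELL,LW}. Indeed, this connection satisfies $\nabla_v(ap)=\si(\partial_v\si)^*p$ for each constant vector $p$.

Consider a second system $(\tilde b,\tilde\si)$, possibly with another number of noises. Assume that $\si$ and $\tilde\si$ have constant rank and that $\si$ is bracket generating. Our main result, stated precisely in Theorem~\ref{thm}, is the following classification:
\begin{equation}\label{eq:main-result}
P_{b,\si}\sim P_{\tilde b,\tilde\si}
\quad\Longleftrightarrow\quad
\begin{cases}
a=\tilde a,\quad \tilde b-b\in E, & \text{if } \frac12<H<1,\\[2pt]
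a=\tilde a,\quad \tilde b-b\in E,\quad \Gamma=\tilde\Gamma, & \text{if } \frac14<H<\frac12 .
\end{cases}
\end{equation}
Hence the Brownian criterion survives for $H>1/2$. For $H<1/2$ exactly one new invariant appears, and it can be computed from a single trajectory. In the planar example above, the solution is equivalent to fBm when $H>1/2$ and singular with respect to it when $H<1/2$.

The result also holds on submanifolds of $\R^m$. It implies that on a compact Riemannian manifold, the fBm obtained by rolling and the fBm obtained by projection in any isometric embedding have equivalent laws, for every $H>1/4$ (Corollary~\ref{cor:riemann}). On a compact non-abelian Lie group, the left and right fBms are equivalent for $H>1/2$ and mutually singular for $H<1/2$.

The exponents can be guessed as follows. During a time $\ell$ the solution moves by about $\ell^H$. If $K-\tilde K$ vanishes to order $j$ on the diagonal, the two equations differ by a relative amount $\ell^{jH}$ on each of $1/\ell$ time intervals. If these differences add up like independent centered variables, the total is $\ell^{jH-1/2}$. This is small for $j=1$ when $H>1/2$, and for $j=2$ when $H>1/4$.

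To turn this into a proof of sufficiency, we write the noise as a sum of two independent fBms. The first one is kept fixed and is used only for Girsanov transforms. The second one is decomposed into smooth pieces indexed by the scale $\ell$, and its coefficient is changed from $\si$ to $\tilde\si$ one thin band of scales at a time. This is in the spirit of Lindeberg's replacement method and of Polchinski's flow of covariances \cite{Po}. Each band acts as a drift. After averaging over the band, the first order term of the Girsanov density vanishes. The second order term is an It\^o integral which only involves $K-\tilde K$. Lemma~\ref{lem:key} bounds it by an integrable function of $\ell$, so that the interpolating laws converge in total variation. For $H\le1/3$ a bound by absolute values is not sufficient, and we use a cancellation due to parity.

For necessity, we recover $\Gamma$ as the limit of a cubic variation of $y$ (Lemma~\ref{lem:observe}). This uses discrete rough paths estimates for weighted sums, in the manner of \cite{LT,LT2,ST}. The new point is that cubic statistics separate all the entries of $\Gamma$, including the part which is invisible when $H=1/2$.

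Several questions remain open. Our proof gives no closed formula for the density, and we do not study its integrability. We do not treat vector fields of varying rank. It would also be natural to consider other Gaussian drivers and Volterra equations.

\subsection{Notation}\label{sec:notation}
We set $\delta f_{st}=f_t-f_s$. The space $C_b^\infty$ consists of the smooth functions which are bounded together with all their derivatives. The derivative along a vector $v$ is $\partial_v$, and $^*$ denotes transposition. For measures, $\ll$, $\sim$ and $\perp$ stand for absolute continuity, equivalence and singularity, and $\|\mu\|_{\rm TV}=\sup_{|F|\le1}|\int F\dd\mu|$. The Lebesgue measure of a set $B$ is $|B|$.

The norm of $L^q(\Omega)$ is $\|\cdot\|_q$. For a random variable $X$, the notation $X=O(\ep)$ means that $\|X\|_q\le C_q\,\ep$ for every $q<\infty$. Constants $C$ may vary between occurrences. They never depend on times, scales or sets of scales, unless this is indicated.

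\section{Preliminary material}\label{sec:preliminary}

Here we recall what is needed from rough paths theory, and we prepare three tools: a decomposition of fBm into scales, an expansion of Girsanov densities, and estimates for weighted sums. We always assume $H\in(1/4,1)$ and $H\neq1/2$. We fix $\ga<H$ so close to $H$ that
\begin{equation}\label{eq:gamma}
\ga>\tfrac12\quad\text{if }H>\tfrac12,\qquad\qquad
\ga>\tfrac14\ \text{ and }\ \min(5\ga,2\ga+1)>4H\quad\text{if }H<\tfrac12.
\end{equation}

\subsection{Rough path above a Gaussian process}\label{sec:rough}

Besides fBm, we shall drive equations by processes of the following kind.

\begin{hypothesis}\label{hyp:w}
The process $w=(w^1,\dots,w^D)$ is continuous, centered and Gaussian, with $w_0=0$. Its components are independent and have stationary increments. Each function $v(t)=\E|w^\mu_t|^2$ satisfies $|v^{(j)}(t)|\le C_0\,t^{2H-j}$ for $t>0$ and $j=0,1,2$.
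\end{hypothesis}

Suppose that $H<1/2$. Up to a constant, $u\mapsto\E[\delta w^\mu_{st}w^\mu_u]$ equals $\frac12(v(|u-s|)-v(|u-t|))$. Its total variation is at most $C|t-s|^{2H}$, as one sees by using the bound on $v'$ within distance $2|t-s|$ of $s$, and the bound on $v''$ elsewhere. Consequently the covariance has two-dimensional $\rho$-variation at most $C|t-s|^{2H}$ on $[s,t]^2$, where $\rho=1/(2H)<2$. The next proposition therefore follows from \cite[Chapters 9, 10 and 15]{FV} and \cite{FV11}. For $H>1/2$ it only involves Young integrals.

\begin{proposition}\label{prop:rde}
Let $w$ satisfy Hypothesis \ref{hyp:w}, and let $b,A_1,\dots,A_D$ be $C_b^\infty$ vector fields on $\R^m$. The constants below depend on $w$ only through $C_0$ and $D$.

\noindent\emph{(1)} The iterated integrals of the dyadic piecewise linear interpolations of $w$ converge in the $\ga$-H\"older rough path metric, in every $L^q$. We denote the first three levels of the limit $\bw$ by $\bw^1,\bw^2,\bw^3$. The $\ga$-H\"older norm of $\bw$ is $O(1)$.

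\noindent\emph{(2)} The equation
\begin{equation}\label{eq:rde-w}
\dd y_t=b(y_t)\,\dd t+A(y_t)\,\dd\bw_t,\qquad y_0=o,
\end{equation}
has a unique solution, which is a continuous function of $\bw$ and whose $\ga$-H\"older norm is $O(1)$. For $f\in C_b^\infty$, $0\le j\le3$ and $s<t$,
\begin{multline}\label{eq:euler}
\delta f(y)_{st}=\partial_bf(y_s)(t-s)+\sum_{i=1}^j\sum_{\mu_1,\dots,\mu_i}\partial_{A_{\mu_1}}\!\cdots\partial_{A_{\mu_i}}f(y_s)\,\bw^{i;\mu_1\dots\mu_i}_{st}\\
+O\big(|t-s|^{(j+1)\ga}+|t-s|^{1+\ga}\big).
\end{multline}

\noindent\emph{(3)} Let $g$ be any $C^1$ path. Whenever the lifted interpolations of $w$ converge along a subsequence, so do those of $w+g$. The limit is the translation of $\bw$ by $g$, and using it in \eqref{eq:rde-w} amounts to adding the term $A(y_t)\dot g_t\,\dd t$.
\end{proposition}

In particular $y$ is a limit of solutions of ordinary differential equations. Suppose that all the vector fields are tangent to a closed submanifold $M$ containing $o$. Then $y$ stays in $M$, and it depends only on the restrictions of the vector fields to $M$.

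\subsection{Decomposition into scales}\label{sec:scales}

We realize $x$ by the formula of Mandelbrot and Van Ness \cite{MVN},
\begin{equation}\label{eq:mvn}
x_t=c_H\int_{\R}\big[(t-s)_+^{H-1/2}-(-s)_+^{H-1/2}\big]\,\dd W_s,
\end{equation}
where $W$ is a two-sided Brownian motion in $\R^d$. For the other noises we use a standard continuous wavelet representation. Fix a nonzero $\chi\in C_c^\infty((0,1))$ and put
\[
\psi_{r,\ell}(u)=\ell^{H-2}\chi'\Big(\frac{u-r}{\ell}\Big),\qquad r\in\R,\quad \ell>0.
\]
For $i=1,2$ let $\cw^i$ be an $\R^{d_i}$-valued white noise on $\R\times(0,\infty)$, with $W,\cw^1,\cw^2$ independent. For an interval of scales $B\subset(0,\infty)$ define
\begin{equation}\label{eq:xi}
\xi^{i,B}_t=\int_{\R\times B}\Big(\int_0^t\psi_{r,\ell}(u)\,\dd u\Big)\cw^i(\dd r,\dd\ell).
\end{equation}
The components of $\xi^{i,B}$ have stationary increments, with variance
\[
v_B(t)=\int_B\ell^{2H-1}G(t/\ell)\,\dd\ell,\qquad G(s)=\int_\R(\chi(s+r)-\chi(r))^2\,\dd r .
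\]
The function $G$ is smooth and even, vanishes at $0$, and is constant outside $[-1,1]$. By scaling, $|v_B^{(j)}(t)|\le C_0t^{2H-j}$ for $j=0,1,2$, with $C_0$ independent of $B$. We normalize $\chi$ so that $v_{(0,\infty)}(t)=t^{2H}$. Then $\xi^{i,(0,\infty)}$ is an fBm.

If $B\subset[\la_0,\infty)$ with $\la_0>0$, the derivative of order $j\ge1$ of $\xi^{i,B}$ has variance $C_j\int_B\ell^{2H-1-2j}\dd\ell<\infty$. Hence $\xi^{i,B}$ is smooth, and Sobolev's embedding gives
\begin{equation}\label{eq:band}
\|\dot\xi^{i,B}\|_{C^1([0,1])}=O(|B|^{1/2}),
\end{equation}
with constants depending on $\la_0$.

In the rest of Section \ref{sec:preliminary} we take
\begin{equation}\label{eq:w}
w=(x,\xi^{1,B_1},\xi^{2,B_2})
\end{equation}
for two intervals $B_1,B_2$, possibly empty. We let $y$ be the solution of \eqref{eq:rde-w}, and we call $\si$ the block of $A$ which multiplies $\dd x$. Hypothesis~\ref{hyp:w} holds uniformly in $B_1,B_2$. Let $\cf_t$ be generated by $\cw^1,\cw^2$ and $(W_s)_{s\le t}$. Let $\cg_r^L$ be generated by the increments of $W$ on $[r-L,r+L]$ and by the restrictions of $\cw^1,\cw^2$ to $[r-L,r+L]\times(0,\infty)$. These $\si$-fields are completed. The next lemma says that $\bw$ is almost local.

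\begin{lemma}\label{lem:local}
Let $H<1/2$, $r\in[0,1]$, $\ell\in(0,1]$ and $L\ge2\ell$. For $j\le 3$ and $s<t$ in $[r-\ell,r+\ell]\cap[0,1]$ there is a variable $\bw^{L,j}_{st}$, measurable for both $\cg^L_r$ and $\cf_t$, such that
\[
\bw^j_{st}-\bw^{L,j}_{st}=O\big(\ell^{j\ga}(\ell/L)^H\big).
\]
\end{lemma}

\begin{proof}
On $[r-\ell,r+\ell]$, let $g$ be the contribution to the increments of $w$ of the noises located to the left of $r-L$. This path is smooth, and $\E|\dot g_u|^2\le C\int_{L/2}^\infty s^{2H-3}\dd s=CL^{2H-2}$. For $x$ this follows by differentiating the kernel in \eqref{eq:mvn}. For $\xi^{i,B_i}$ it holds because only scales larger than $L/2$ contribute. As $1-H>H$, the total variation of $g$ is $O(\ell L^{H-1})=O(\ell^\ga(\ell/L)^H)$. Let $\bw^L$ be the lift of $w-g$, given by Proposition~\ref{prop:rde}(3). It has the required measurability. Each term of $\bw^j-\bw^{L,j}$ contains at least one integration against $g$, which gives the estimate.
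\end{proof}

\subsection{Girsanov transforms}\label{sec:girsanov}

For a $\ga$-H\"older function $f$ on $[0,1]$, extended by zero to negative times, set
\[
\cd f(t)=
\begin{cases}
c\int_0^t(t-u)^{-H-1/2}f(u)\,\dd u, & H<1/2,\\[3pt]
c\int_{-\infty}^t(t-u)^{-H-1/2}\big(f(t)-f(u)\big)\,\dd u, & H>1/2.
\end{cases}
\]
This is a fractional integral or derivative of order $|H-1/2|$, and $\|\cd f\|_{L^2([0,1])}\le C\|f\|_{C^\ga}$. After an integration by parts, \eqref{eq:mvn} is a pathwise linear function of $W$. We choose $c$ so that adding $\int_0^\cdot\cd f$ to $W$ on $[0,1]$ adds $\int_0^\cdot f$ to $x$.

Let $\ell\in(0,1]$, $-\ell<r<t\le 1$ and $r^+=\max(r,0)$. For adapted matrix-valued processes $f,g$ on $I=[r^+,(r+\ell)\wedge1]$, of compatible sizes, define
\begin{equation}\label{eq:B}
\cb^{r,\ell}_t(f,g)=\cd(\psi_{r,\ell}f)(t)\int_0^t\cd(\psi_{r,\ell}\,g)(s)\,\dd W_s .
\end{equation}
The integral is an It\^o integral, and its integrand vanishes for $s<r^+$. Therefore
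\begin{equation}\label{eq:move}
\cb^{r,\ell}_t(fQ,g)=\cb^{r,\ell}_t(f,Qg)\quad\text{for every bounded $\cf_{r^+}$-measurable matrix $Q$.}
\end{equation}
If $H<1/2$ we put $[f]=\sup_{u\in I}\|f_u\|_4$. If $H>1/2$ we add to this quantity the term $\ell^\ga\sup_{u\neq v\in I}\|\delta f_{uv}\|_4/|u-v|^\ga$. Finally, let
\[
\omega(\tau)=\ell^{H-1}\tau^{1/2-H}(\ell+\tau)^{-1},\qquad\tau>0 .
\]
Direct integration gives
\begin{equation}\label{eq:omega}
\int_0^\infty\omega^2=C\ell^{-2},\qquad
\int_L^\infty\omega^2\le C\ell^{-2}\Big(\frac\ell L\Big)^{2H},\qquad
\int_0^1\omega\le C\ell^{\min(H,1/2)-1}.
\end{equation}

\begin{lemma}\label{lem:B}
We have $\|\cb^{r,\ell}_t(f,g)\|_2\le C\ell^{-1}\omega(t-r^+)\,[f]\,[g]$. If the It\^o integral in \eqref{eq:B} is restricted to $s\ge r^++L$, the bound holds with an extra factor $(\ell/L)^H$.
\end{lemma}

\begin{proof}
We claim that $\|\cd(\psi_{r,\ell}f)(t)\|_4\le C[f]\,\omega(\tau)$, where $\tau=t-r^+$. The function $\psi_{r,\ell}f$ is supported in $I$ and is bounded by $C\ell^{H-2}[f]$ in $L^4$. If $\tau>2\ell$, both formulas for $\cd$ thus give the bound $C\ell^{H-1}\tau^{-H-1/2}[f]$. If $\tau\le2\ell$ and $H<1/2$, we get $C\ell^{H-2}\tau^{1/2-H}[f]$. If $\tau\le2\ell$ and $H>1/2$, the range $u<r^+$ gives this same bound. The range $r^+\le u\le t$ gives $C\ell^{H-2-\ga}\tau^{\ga+1/2-H}[f]$, which is not larger; here we use $\ga>H-1/2$. This proves the claim. We conclude with the inequalities of H\"older and Burkholder, together with \eqref{eq:omega}.
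\end{proof}

We now add a smooth noise to \eqref{eq:rde-w}. Let $\zeta$ be either a smooth deterministic path, or a process $\xi^{i,B}$ with $B\cap B_i=\emptyset$ and $\inf B>0$. Let $\Theta\in C_b^\infty$ be a matrix-valued function such that $\Theta\dot\zeta$ takes values in $\R^d$. For $\ep\in[0,1]$ let $y^\ep$ solve \eqref{eq:rde-w} with the additional term $\ep\,(\si\Theta)(y^\ep_t)\dot\zeta_t\,\dd t$. Define also, in terms of the unperturbed solution $y$,
\begin{equation}\label{eq:Z}
Z^\Theta_\ell=\int_0^1\Big(\int_{-\ell}^t\cb_t^{r,\ell}\big(\Theta(y),\Theta(y)^*\big)\,\dd r\Big)\cdot\dd W_t .
\end{equation}

\begin{lemma}\label{lem:girsanov}
\emph{(1)} The laws of $y^1$ and $y$ are equivalent.

\noindent\emph{(2)} If $\zeta=\xi^{i,B}$ with $B\subset[\la_0,1]$, then for every Borel functional $F$ with $|F|\le1$,
\[
\Big|\E F(y^1)-\E F(y)-\int_B\E\big[F(y)Z^\Theta_\ell\big]\dd\ell\Big|\le C_{\la_0}|B|^{3/2}.
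\]
\end{lemma}

\begin{proof}
Condition on $\cf_0$. Taking limits of piecewise linear approximations along a subsequence, we write $y=\Phi(W)$ for a non-anticipating functional $\Phi$. Let $\hat W=W+\ep\int_0^\cdot\cd(\Theta(y^\ep)\dot\zeta)$. By Proposition~\ref{prop:rde}(3) we have $y^\ep=\Phi(\hat W)$. Hence $\dd\hat W_t=\dd W_t+\ep\beta_t(\hat W)\dd t$, with $\beta=\cd(\Theta(\Phi)\dot\zeta)$. Both $\beta(W)$ and $\beta(\hat W)$ belong to $L^2([0,1])$ almost surely. Under these two conditions the law of $\hat W$ is equivalent to Wiener measure, with the usual exponential density \cite[Theorem 7.7]{LS}. Thus $(y^\ep,\zeta)$ has the law of $(y,\zeta)$ under the probability with density
\[
\ce(\ep)=\exp\Big(\ep N_1-\frac{\ep^2}2\langle N\rangle_1\Big),\qquad N_t=\int_0^t\cd(\Theta(y)\dot\zeta)(s)\cdot\dd W_s .
\]
This proves (1).

For (2), we expand $\ce$ to second order at $\ep=0$. Its third derivative is $\ce(\ep)(\hat N_1^3-3\hat N_1\langle N\rangle_1)$, where $\hat N=N-\ep\langle N\rangle$. Under the new probability, $\hat N$ is a local martingale with bracket $\langle N\rangle$. Burkholder's inequality and \eqref{eq:band} give
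\[
\E|\ce'''(\ep)|\le C\,\E\|\cd(\Theta(y^\ep)\dot\zeta)\|^3_{L^2}\le C\,\E\big[\|\dot\zeta\|_{C^1}^3(1+\|y^\ep\|_{C^\ga})^3\big]\le C_{\la_0}|B|^{3/2}.
\]
Here we applied Proposition~\ref{prop:rde} to the driver $(w,\ep\zeta)$. So $\ce(1)$ equals $1+N_1+\frac12(N_1^2-\langle N\rangle_1)$, up to an error of order $|B|^{3/2}$ in $L^1$.

Next, we average over $\zeta$, which is independent of $(W,w)$. Put $\beta^{r,\ell}=\cd(\psi_{r,\ell}\Theta(y))$ and $N^{r,\ell}_t=\int_0^t(\beta_s^{r,\ell})^*\dd W_s$. By \eqref{eq:xi} and the stochastic Fubini theorem, $N_1=\int_{\R\times B}N_1^{r,\ell}\cdot\cw^i(\dd r,\dd\ell)$. Hence $\E[N_1|W,w]=0$, and
\[
\frac12\E\big[N_1^2-\langle N\rangle_1\,\big|\,W,w\big]=\frac12\int_B\int_{-\ell}^1\Big(|N_1^{r,\ell}|^2-\int_0^1|\beta_t^{r,\ell}|^2\dd t\Big)\dd r\,\dd\ell .
\]
By It\^o's formula, the expression in parentheses is $2\int_0^1(\beta^{r,\ell}_tN^{r,\ell}_t)\cdot\dd W_t$. Since $\beta^{r,\ell}_tN^{r,\ell}_t=\cb^{r,\ell}_t(\Theta(y),\Theta(y)^*)$, the right-hand side equals $\int_BZ^\Theta_\ell\dd\ell$. The exchanges of integrals are justified by Lemma~\ref{lem:B}.
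\end{proof}

\subsection{Weighted sums}\label{sec:weighted}

Our first estimate expresses that centered, almost local variables average out. The decomposition used in its proof is the classical one for mixingales.

\begin{lemma}\label{lem:average}
Let $H<1/2$, $\ell\in(0,1]$, $0\le\theta<\ga$ and $f\in C_b^\infty$. Let $I\subset[0,1]$ be an interval, and let $(F(r))_{r\in I}$ be a measurable family of centered variables in the Wiener chaoses of order at most $3$. Assume that $\|F(r)\|_2\le\Lambda$ and that
\[
\big\|F(r)-\E[F(r)|\cg_r^L]\big\|_2\le\Lambda(\ell/L)^H\quad\text{for all }L\ge2\ell .
\]
Then $\|\int_If(y_r)F(r)\,\dd r\|_2\le C\Lambda\,\ell^\theta|I|^{1-\theta}$.
\end{lemma}

\begin{proof}
Set $E_0(r)=0$ and $E_j(r)=\E[F(r)|\cg_r^{2^j\ell}]$ for $j\ge1$. Then $F=\sum_{j\ge1}F_j$, with $F_j=E_j-E_{j-1}$. The variables $F_j(r)$ are centered and satisfy $\|F_j(r)\|_2\le C\Lambda2^{-jH}$. Moreover $F_j(r)$ and $F_j(r')$ are independent when $|r-r'|>2^{j+1}\ell$. For an interval $J\subset I$ we deduce, using $\theta<H<1/2$, that
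\[
\Big\|\int_JF(r)\,\dd r\Big\|_2\le C\Lambda\sum_{j\ge1}2^{-jH}|J|\min\Big(1,\frac{2^j\ell}{|J|}\Big)^{1/2}\le C\Lambda\,\ell^\theta|J|^{1-\theta}.
\]
By hypercontractivity the same bound holds in $L^4$. On the other hand, $r\mapsto f(y_r)$ is bounded and $\ga$-H\"older in $L^4$. Since $\ga+1-\theta>1$, Young's inequality for the product $L^4\times L^4\to L^2$ finishes the proof.
\end{proof}

We turn to sums along the grid $t_k=kh$, where $h=1/n$. Here $w=x$, so that $y$ solves \eqref{eq:rde}. For $\phi\in C_c^\infty((0,1))$ and a function $g_{st}$ of two times, put
\[
\langle g,\phi\rangle_k=-\int_0^1\phi'(u)\,g_{t_k,t_k+hu}\,\dd u .
\]
We call a triple $(\phi_1,\phi_2,\phi_3)$ \emph{orthogonal} if the Wiener integrals $\int\phi_j\,\dd x^1$ are uncorrelated.

\begin{proposition}\label{prop:sums}
Let $f\in C_b^\infty$ and $t\in[0,1]$. All sums run over the $k\ge 0$ such that $t_k<t$.

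\noindent\emph{(1)} Let $G_k$ be a fixed square integrable functional, evaluated at the lift of the rescaled path $(h^{-H}\delta x_{t_k,t_k+hu})_{u\in[0,1]}$. Then $h\sum f(y_{t_k})G_k\to\E[G_0]\int_0^tf(y_s)\dd s$ in $L^1$.

\noindent\emph{(2)} Let $H<1/2$, let $(\phi_1,\phi_2,\phi_3)$ be orthogonal, and let $F_k=h^{-3H}\prod_{j=1}^3\langle\delta x^{\alpha_j},\phi_j\rangle_k$ for some indices $\alpha_j$. Then $\|\sum f(y_{t_k})F_k\|_2\le Ch^{-1/2}$.

\noindent\emph{(3)} Let $H<1/2$. Then $\sum f(y_{t_k})\bx^{2;\alpha\beta}_{t_kt_{k+1}}$, for $\alpha\ne\beta$, and $\sum f(y_{t_k})\bx^{3}_{t_kt_{k+1}}$ tend to $0$ in $L^2$.
\end{proposition}

\begin{proof}
(1) By self-similarity, $(G_k)$ has the law of a stationary sequence which does not depend on $n$. This sequence is ergodic, since by \eqref{eq:mvn} it is a factor of the increments of $W$. Freeze $f(y_{t_k})$ on blocks of $p$ consecutive indices. The error in $L^1$ is then at most $C(ph)^\ga+C\|p^{-1}\sum_{k<p}G_k-\E G_0\|_2$. Let $n\to\infty$ and then $p\to\infty$.

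(2) The three factors of $F_k$ are uncorrelated. The correlation between a factor of $F_k$ and a factor of $F_l$ is at most $C(1+|k-l|)^{2H-2}$, which is summable. In Wick's formula for $\E[F_kF_l]$ or for $\E[\delta x^\alpha_{st_k}\delta x^\alpha_{st_l}F_kF_l]$, each nonzero term contains such a correlation. With hypercontractivity we get, for grid points $s<u$,
\[
\sum_{s\le t_k<u}F_k=O\big(h^{-1/2}|u-s|^{1/2}\big),\qquad
\sum_{s\le t_k<u}\delta x_{st_k}F_k=O\big(h^{-1/2}|u-s|^{H+1/2}\big).
\]
Put $g=(\nabla f)\si$ and $\varrho_{su}=\delta f(y)_{su}-g(y_s)\delta x_{su}$. By \eqref{eq:euler}, $\varrho_{su}=O(|u-s|^{2\ga})$. The quantity $S_{su}=\sum_{s\le t_k<u}\varrho_{st_k}F_k$ vanishes on consecutive grid points. For grid points $s<u<v$,
\[
S_{sv}-S_{su}-S_{uv}=\varrho_{su}\sum_{u\le t_k<v}F_k+\delta g(y)_{su}\sum_{u\le t_k<v}\delta x_{ut_k}F_k=O\big(h^{-1/2}|v-s|^{2\ga+1/2}\big).
\]
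As $2\ga+1/2>1$, the discrete sewing lemma \cite[Lemma 2.5]{LT} gives $\|S_{0u}\|_2\le Ch^{-1/2}$. The claim follows.

(3) Suppose that two processes $p,p'$ satisfy $p_s=O(1)$, $p'_s=O(1)$, $\delta p'_{su}=O(|u-s|^\ga)$ and $\delta p_{su}-p'_s\delta x_{su}=O(|u-s|^{2\ga})$, with $1/4<\ga<H<1/2$. The estimate for weighted sums in the second chaos (\cite[Corollary 4.9]{LT}, see also \cite[Section 2.5]{ST}) states that the $L^2$ norm of $\sum p_{t_k}(\bx^2_{t_kt_{k+1}}-\E\bx^2_{t_kt_{k+1}})$ is at most $Ch^{\eta}$, for any $\eta<2H-1/2$. Taking $p=f(y)$ proves the first assertion.

For the second one, let $F(r)=\bx^3_{t_kt_{k+1}}$ for $r\in[t_k,t_{k+1})$. This variable is odd in $W$, hence centered. By Lemma~\ref{lem:local}, it satisfies the assumptions of Lemma~\ref{lem:average} with $\ell=h$ and $\Lambda=Ch^{3\ga}$. Our sum equals $h^{-1}\int f(y_r)F(r)\dd r+O(h^{4\ga-1})$. Choosing $\theta=1/4$, we bound its $L^2$ norm by $C(h^{3\ga-3/4}+h^{4\ga-1})$, which tends to $0$.
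\end{proof}

\section{Comparison of laws in the case $H>1/4$}

We can now prove \eqref{eq:main-result}. Fix a closed submanifold $M\subset\R^m$ without boundary, possibly $\R^m$ itself, and a starting point $o\in M$. The constant rank assumption takes the following form.

\begin{hypothesis}\label{hyp:sigma}
The vector fields $b,\si_1,\dots,\si_d$ belong to $C_b^\infty$ and are tangent to $M$. There is $\si^+\in C_b^\infty(\R^m;\R^{d\times m})$ such that $\si\si^+\si=\si$ on $M$.
\end{hypothesis}

Such a $\si^+$ is provided by the Moore--Penrose inverse when $M=\R^m$ and $a$ is uniformly elliptic, and also when $M$ is compact and $\si$ has constant rank on $M$.

\begin{theorem}\label{thm}
Let $H\in(1/4,1)$, $H\ne1/2$. Let $(b,\si)$ and $(\tilde b,\tilde\si)$ satisfy Hypothesis~\ref{hyp:sigma}, with $d$ and $\tilde d$ noises respectively. Write $P=P_{b,\si}$ and $\tilde P=P_{\tilde b,\tilde\si}$. With the notation \eqref{eq:Gamma}, consider the following conditions at a point $z\in M$:
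\begin{enumerate}[label=\emph{(C\arabic*)}]
\item $a(z)=\tilde a(z)$;
\item $\tilde b(z)-b(z)\in E_z$;
\item $H>1/2$, or $\Gamma(z)=\tilde\Gamma(z)$.
\end{enumerate}
Then the following assertions hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If \emph{(C1)--(C3)} hold at every point of $M$, then $P\sim\tilde P$.
\item The restrictions of $P$ and $\tilde P$ to the set of paths which visit a point where \emph{(C1)} or \emph{(C3)} fails are mutually singular. In particular $P\perp\tilde P$ if one of these conditions fails at $o$.
\item Assume that $M$ is connected, and that $\si_1,\dots,\si_d$ and their iterated Lie brackets span $T_zM$ for every $z\in M$. If $P\ll\tilde P$, then \emph{(C1)--(C3)} hold at every point of $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
The proof relies on Lemmas \ref{lem:key} and \ref{lem:observe}, which are established afterwards.

\smallskip
\noindent{\bf Step 1:} Replacing one part of the noise. Let $\Theta^i\in C_b^\infty(\R^m;\R^{d\times d_i})$ for $i=1,2$, and put
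\[
\Delta(z,z')=\Theta^2(z)\Theta^2(z')^*-\Theta^1(z)\Theta^1(z')^* .
\]
Assume that, for all $z\in M$,
\begin{equation}\label{eq:contact}
\Delta(z,z)=0,\qquad\text{and, if $H<1/2$,}\qquad \partial_v\Delta(\cdot,z)(z)=0\ \text{ for all }v\in E_z .
\end{equation}
Let $Q_i=P_{b,(\si,\si\Theta^i)}$, where the matrix $(\si,\si\Theta^i)$ has $d+d_i$ columns. We claim that $Q_1\sim Q_2$.

Denote by $Q[B_1,B_2]$ the law of the solution of \eqref{eq:rde-w} with $A=(\si,\si\Theta^1,\si\Theta^2)$ and with the driver \eqref{eq:w}. Thus $Q_1=Q[(0,\infty),\emptyset]$ and $Q_2=Q[\emptyset,(0,\infty)]$. For $\la\in(0,1]$ let
\[
Q^\la=Q[(0,\la],(\la,\infty)] .
\]
Both $Q^\la$ and $Q_1$ are obtained from $Q[(0,\la],\emptyset]$ by adding a smooth noise. Proposition~\ref{prop:rde}(3) and Lemma~\ref{lem:girsanov}(1) show that $Q^\la\sim Q_1$.

Now let $\la_0\le\la'<\la\le1$ and $B=(\la',\la]$. Start from the equation with $B_1=(0,\la']$ and $B_2=(\la,\infty)$, in which the band $B$ is missing. Adding $\si\Theta^1\dot\xi^{1,B}\dd t$ produces $Q^\la$, while adding $\si\Theta^2\dot\xi^{2,B}\dd t$ produces $Q^{\la'}$. We apply Lemma~\ref{lem:girsanov}(2) to both perturbations and subtract. By Lemma~\ref{lem:key}, there is $\kappa>0$ such that
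\begin{align*}
\|Q^\la-Q^{\la'}\|_{\rm TV}&\le\int_{\la'}^\la\|Z_\ell^{\Theta^2}-Z_\ell^{\Theta^1}\|_2\,\dd\ell+C_{\la_0}(\la-\la')^{3/2}\\
&\le C\int_{\la'}^\la\ell^{\kappa-1}\dd\ell+C_{\la_0}(\la-\la')^{3/2}.
\end{align*}
Sum this inequality over a partition of $[\la_0,\la]$ and let the mesh tend to $0$. The last term disappears, and we obtain
\begin{equation}\label{eq:cauchy}
\|Q^\la-Q^{\la_0}\|_{\rm TV}\le C\la^\kappa,\qquad 0<\la_0<\la\le1 .
\end{equation}
Hence $Q^\la$ converges in total variation as $\la\to0$.

To identify the limit, compare the driver $w^\la$ of $Q^\la$ with $w^0=(x,0,\xi^{2,(0,\infty)})$. We have $\sup_t\E|w^\la_t-w^0_t|^2\le C\la^{2H}$. The cross covariances of $w^\la$ and $w^0$ are covariances of $x$ or of processes of the form \eqref{eq:xi}, so they obey the uniform bounds of Section~\ref{sec:rough}. Under these conditions the lifts converge in probability, by \cite[Theorem 15.37]{FV} if $H<1/2$ and by interpolation of H\"older norms if $H>1/2$. Thus $Q^\la\to Q_2$ weakly, and by \eqref{eq:cauchy} in total variation. Since $Q^\la\ll Q_1$ for each $\la$, we get $Q_2\ll Q_1$. Condition \eqref{eq:contact} is symmetric in $\Theta^1$ and $\Theta^2$, so the claim follows.

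\smallskip
\noindent{\bf Step 2:} Proof of (i). By (C1), the matrices $\si$ and $\tilde\si$ have the same range on $M$. Take $\Theta^1=\si^+\si$ and $\Theta^2=\si^+\tilde\si$. Then $\si\Theta^1=\si$ and $\si\Theta^2=\tilde\si$ on $M$, and with the notation \eqref{eq:K},
\[
\Delta(z,z')=\si^+(z)\big(\tilde K(z,z')-K(z,z')\big)\si^+(z')^* .
\]
The middle factor vanishes on the diagonal by (C1). If $H<1/2$, then (C3) and \eqref{eq:Gamma} give $(\partial_v\si)\si^*=(\partial_v\tilde\si)\tilde\si^*$ for all $v\in E_z$. So \eqref{eq:contact} holds. The sum of two independent fBms divided by $\sqrt2$ is an fBm. Step 1, applied with $\si/\sqrt2$ in place of $\si$, therefore yields
\[
P_{b,\si}=P_{b,(\si,\si)/\sqrt2}\sim P_{b,(\si,\tilde\si)/\sqrt2}.
\]
Exchanging the roles of $\si$ and $\tilde\si$, we see that the last law is also equivalent to $P_{b,\tilde\si}$. Finally $P_{b,\tilde\si}\sim P_{\tilde b,\tilde\si}$, by (C2) and Lemma~\ref{lem:girsanov}(1) with $\Theta=\tilde\si^+(\tilde b-b)$ and $\zeta_t=t$.

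\smallskip
\noindent{\bf Step 3:} Proof of (ii). Let $\Upsilon=a$ if $H>1/2$ and $\Upsilon=(a,\Gamma)$ if $H<1/2$, and define $\tilde\Upsilon$ likewise. Lemma~\ref{lem:observe} provides functionals $\Upsilon^n_t$ on path space such that $\Upsilon^n_t(y)$ converges to $\int_0^t\Upsilon(y_s)\dd s$ in $P$-probability, and to $\int_0^t\tilde\Upsilon(y_s)\dd s$ in $\tilde P$-probability. Pass to a subsequence along which both convergences are almost sure, for all rational $t$. Let $\mathcal A$ and $\tilde{\mathcal A}$ be the sets of paths for which the first, respectively the second, convergence holds. Then $P(\mathcal A)=\tilde P(\tilde{\mathcal A})=1$. By continuity, a path in $\mathcal A\cap\tilde{\mathcal A}$ satisfies $\Upsilon(y_s)=\tilde\Upsilon(y_s)$ for all $s$. This proves (ii).

\smallskip
\noindent{\bf Step 4:} Proof of (iii). Under $P$, every nonempty open subset of $M$ is visited with positive probability. Indeed, by Chow's theorem a Lipschitz control steers the equation without drift from $o$ into this set. If the control is run in a short time, the drift moves the endpoint arbitrarily little. The lift of the control belongs to the support of $\bx$ \cite[Section 15.8]{FV}, and the solution map is continuous.

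Suppose that $P\ll\tilde P$. By (ii), the open set where (C1) or (C3) fails is $P$-almost surely not visited. It is therefore empty. Next, let $\pi=\Id-\si\si^+$. For $z\in M$ the kernel of $\pi(z)$ is $E_z$, so $\pi\si=\pi\tilde\si=0$ on $M$ by (C1). Lemma~\ref{lem:observe}(3) thus applies to both equations. The argument of Step 3 shows that the open set $\{\pi b\ne\pi\tilde b\}$ is $P$-almost surely not visited. It is empty as well, which is (C2).
\end{proof}

It remains to prove the two lemmas. The first one bounds the cost of exchanging a single scale.

\begin{lemma}\label{lem:key}
Assume \eqref{eq:contact}. Let $y$ solve \eqref{eq:rde-w} with $A=(\si,\si\Theta^1,\si\Theta^2)$ and with the driver \eqref{eq:w}. There are $\kappa>0$ and $C$, independent of $B_1$ and $B_2$, such that
\[
\|Z_\ell^{\Theta^2}-Z_\ell^{\Theta^1}\|_2\le C\ell^{\kappa-1},\qquad 0<\ell\le1 .
\]
\end{lemma}

\begin{proof}
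Write $\cb=\cb^{r,\ell}_t$ and $J_t(r)=\cb(\Theta^2(y),\Theta^2(y)^*)-\cb(\Theta^1(y),\Theta^1(y)^*)$. By \eqref{eq:Z} and the It\^o isometry, we have to bound $\int_{-\ell}^tJ_t(r)\dd r$ in $L^2([0,1]\times\Omega)$.

\smallskip
\noindent{\bf Step 1:} Decomposition of $J_t(r)$. Put $X^i_u=\Theta^i(y_u)-\Theta^i(y_{r^+})$. Bilinearity, \eqref{eq:move} and $\Delta(y_{r^+},y_{r^+})=0$ give
\begin{equation}\label{eq:J}
J_t(r)=\cb\big(\Delta(y,y_{r^+}),\Id\big)+\cb\big(\Id,\Delta(y,y_{r^+})^*\big)+\sum_{i=1}^2(-1)^i\,\cb\big(X^i,(X^i)^*\big).
\end{equation}
By Proposition~\ref{prop:rde}, $[X^i]$ and $[\Delta(y,y_{r^+})]$ are at most $C\ell^\ga$. Lemma~\ref{lem:B} yields
\[
\|J_t(r)\|_2\le C\ell^{\ga-1}\omega(t-r^+).
\]
So the range $-\ell<r<0$ contributes at most $C\ell^\ga\omega(t)$, whose norm in $L^2(\dd t)$ is at most $C\ell^{\ga-1}$ by \eqref{eq:omega}. If $H>1/2$, the range $0\le r<t$ contributes at most $C\ell^{\ga-3/2}$, again by \eqref{eq:omega}. In this case the lemma holds with $\kappa=\ga-1/2$. From now on $H<1/2$ and $0\le r<t$.

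\smallskip
\noindent{\bf Step 2:} Reduction to Gaussian polynomials. Apply \eqref{eq:euler} to $\Theta^1$ and $\Theta^2$ on $[r,u]$, for $u\le r+\ell$. The columns of $A(y_r)$ belong to $E_{y_r}$. Therefore \eqref{eq:contact} cancels the first order term of $\Delta(y_u,y_r)$, and
\[
\Delta(y_u,y_r)=\sum_{\mu,\nu}f_{\mu\nu}(y_r)\,\bw^{2;\mu\nu}_{ru}+O(\ell^{3\ga}+\ell),\qquad
X^i_u=\sum_\mu f^i_\mu(y_r)\,\bw^{1;\mu}_{ru}+O(\ell^{2\ga}),
\]
with coefficients in $C_b^\infty$ and adapted remainders. We insert these expansions in \eqref{eq:J}. By Lemma~\ref{lem:B} and \eqref{eq:omega}, the terms containing a remainder contribute to $\|\int_0^tJ_t(r)\dd r\|_2$ at most
\[
C\ell^{-1}\,\ell^{H-1}(\ell^{3\ga}+\ell).
\]
This is a bound of the required form, since $H+3\ga>1$. The coordinates of the other terms are finite sums of products $f(y_r)F(r)$. Here $f\in C_b^\infty$, and $F(r)$ is a coordinate of one of the vectors
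\begin{equation}\label{eq:F}
\cb\big(\bw^{2;\mu\nu}_{r\cdot}\Id,\Id\big),\qquad
\cb\big(\Id,\bw^{2;\mu\nu}_{r\cdot}\Id\big),\qquad
\cb\big(\bw^{1;\mu}_{r\cdot}\Id,\bw^{1;\nu}_{r\cdot}\Id\big).
\end{equation}

\smallskip
\noindent{\bf Step 3:} Cancellation. Each $F(r)$ lies in the chaoses of order at most $3$. It changes sign when $(W,\cw^1,\cw^2)$ does, so it is centered. Lemma~\ref{lem:B} gives $\|F(r)\|_2\le C\ell^{2\ga-1}\omega(t-r)$. Let $L\ge2\ell$. In \eqref{eq:F}, replace $\bw$ by the rough path $\bw^L$ of Lemma~\ref{lem:local}, and stop the It\^o integral at time $t\wedge(r+L)$. The resulting variable is $\cg_r^L$-measurable. Lemmas \ref{lem:local} and \ref{lem:B} bound the error, so that
\[
\big\|F(r)-\E[F(r)|\cg^L_r]\big\|_2\le C\ell^{2\ga-1}\omega(t-r)(\ell/L)^H .
\]
Since $2\ga>1/2$, we can choose $\theta\in[0,1/2-H)$ such that $2\ga+H+\theta>1$. Note that $\theta<1/4<\ga$. For $p\ge0$ let $I_p=\{r\in[0,t]:2^{-p-1}<t-r\le2^{-p}\}$. On $I_p$ we have $\omega(t-r)\le C\ell^{H-1}2^{p(H+1/2)}$. Applying Lemma~\ref{lem:average} on each $I_p$, we get
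\[
\Big\|\int_0^tf(y_r)F(r)\,\dd r\Big\|_2\le C\ell^{2\ga+H+\theta-2}\sum_{p\ge0}2^{-p(1/2-H-\theta)}\le C\ell^{(2\ga+H+\theta-1)-1}.
\]
This holds uniformly in $t$, which completes the proof.
\end{proof}

The second lemma recovers the three invariants from one path. Its first assertion is the usual quadratic variation \cite{CNW,LT2}. The third one is a form of the trapezoid rule for rough integrals \cite{LST}. We include their short proofs.

\begin{lemma}\label{lem:observe}
There are Borel functionals $a^n_t$ and $\Gamma^n_t$ on $C([0,1];\R^m)$, depending on $H$ but not on $(b,\si)$, with the following properties. If $y$ solves \eqref{eq:rde} under Hypothesis~\ref{hyp:sigma} and $t\in[0,1]$, then in probability as $n\to\infty$:
\begin{enumerate}[label=\emph{(\arabic*)}]
\item $a^n_t(y)\to\int_0^ta(y_s)\,\dd s$;
\item if $H<1/2$, $\Gamma^n_t(y)\to\int_0^t\Gamma(y_s)\,\dd s$;
\item if $\pi\in C_b^\infty(\R^m;\R^{m\times m})$ satisfies $\pi\si=0$ on $M$,
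\[
\sum_{t_k<t}\frac{\pi(y_{t_k})+\pi(y_{t_{k+1}})}2\,\delta y_{t_kt_{k+1}}\to\int_0^t(\pi b)(y_s)\,\dd s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Expansion \eqref{eq:euler} also holds for the coordinate functions, whose derivatives are bounded.

\smallskip
\noindent{\bf Step 1:} Proof of (1) and (3). Take $a^n_t(y)=h^{1-2H}\sum_{t_k<t}\delta y_{t_kt_{k+1}}(\delta y_{t_kt_{k+1}})^*$. We have $\delta y_{t_kt_{k+1}}=\si(y_{t_k})\delta x_{t_kt_{k+1}}+O(h^{2\ga}+h)$, and $\min(2\ga,1)>H$. Hence (1) follows from Proposition~\ref{prop:sums}(1).

If $H>1/2$, the $k$-th term in (3) is $h(\pi b)(y_{t_k})+O(h^{2\ga})$, which suffices. Let $H<1/2$. Differentiating $\pi\si_\beta=0$ along $\si_\alpha$ gives $(\partial_{\si_\alpha}\pi)\si_\beta=-\pi\,\partial_{\si_\alpha}\si_\beta$ on $M$. We use \eqref{eq:euler} with $j=3$, and we write products of iterated integrals as sums of iterated integrals. The $k$-th term becomes
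\[
h(\pi b)(y_{t_k})+\frac12\sum_{\alpha\neq\beta}(\pi\,\partial_{\si_\alpha}\si_\beta)(y_{t_k})\big(\bx^{2;\alpha\beta}_{t_kt_{k+1}}-\bx^{2;\beta\alpha}_{t_kt_{k+1}}\big)+g(y_{t_k})\,\bx^3_{t_kt_{k+1}}+O(h^{4\ga}+h^{1+\ga}),
\]
for some tensor-valued $g\in C_b^\infty$. Now (3) follows from Proposition~\ref{prop:sums}(3).

\smallskip
\noindent{\bf Step 2:} Cubic variations. Let $H<1/2$. Fix an orthogonal triple $(\phi_1,\phi_2,\phi_3)$ in $C_c^\infty((0,1))$ and indices $i_1,i_2,i_3$. Consider the statistic
\begin{equation}\label{eq:cubic}
V^n_t=h^{1-4H}\sum_{t_k<t}\ \prod_{j=1}^3\langle\delta y^{i_j},\phi_j\rangle_k .
\end{equation}
By \eqref{eq:euler},
\[
\langle\delta y^i,\phi\rangle_k=\sum_\alpha\si^i_\alpha(y_{t_k})\langle\delta x^\alpha,\phi\rangle_k+\sum_{\alpha,\beta}(\partial_{\si_\alpha}\si^i_\beta)(y_{t_k})\langle\bx^{2;\alpha\beta},\phi\rangle_k+O(h^{3\ga}+h).
\]
Expand the product in \eqref{eq:cubic}. By Proposition~\ref{prop:sums}(2), the terms made of three first order factors have total $L^2$ norm at most $Ch^{1-4H}h^{3H}h^{-1/2}=Ch^{1/2-H}$. The terms containing a remainder, or at least two second order factors, add up to $O(h^{-4H}(h^{5\ga}+h^{2\ga+1}))$. Both contributions vanish in the limit, by \eqref{eq:gamma}.

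The remaining terms have one second order factor and two first order factors, and Proposition~\ref{prop:sums}(1) applies to them. To compute their means, put
\[
R_\phi(u)=\E\Big[x^1_u\int\phi\,\dd x^1\Big],\qquad T(\phi_1,\phi_2,\phi_3)=\int\phi_1(u)R_{\phi_2}(u)R'_{\phi_3}(u)\,\dd u .
\]
The function $R_\phi$ is smooth, and the Fourier transform of $R'_\phi$ is $c|\eta|^{1-2H}\hat\phi(\eta)$ with $c>0$. Take $h=1$ and apply Wick's formula to the piecewise linear approximations of $\bx^{2;\alpha\beta}$. The pairing of $\phi_2$ with $\phi_3$ vanishes by orthogonality. In the limit we find
\begin{multline*}
\E\big[\langle\bx^{2;\alpha\beta},\phi_1\rangle_0\,\langle\delta x^\mu,\phi_2\rangle_0\,\langle\delta x^\nu,\phi_3\rangle_0\big]\\
=\mathbf 1_{\{\alpha=\mu,\,\beta=\nu\}}T(\phi_1,\phi_2,\phi_3)+\mathbf 1_{\{\alpha=\nu,\,\beta=\mu\}}T(\phi_1,\phi_3,\phi_2).
\end{multline*}
In view of \eqref{eq:Gamma}, this proves that in probability
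\begin{equation}\label{eq:cubic-limit}
V^n_t\to\sum_{(p,q,r)}T(\phi_p,\phi_q,\phi_r)\int_0^t\Gamma^{i_pi_qi_r}(y_s)\,\dd s,
\end{equation}
where $(p,q,r)$ runs over the six permutations of $(1,2,3)$.

\smallskip
\noindent{\bf Step 3:} Separation of the six terms. We show that the vectors $(T(\phi_p,\phi_q,\phi_r))_{(p,q,r)}$ span $\R^6$ as the orthogonal triple varies. A fixed linear combination of statistics \eqref{eq:cubic} then isolates the term $\Gamma^{i_1i_2i_3}$ in \eqref{eq:cubic-limit}, and this defines $\Gamma^n_t$.

Suppose that real numbers $c_{pqr}$ satisfy
\begin{equation}\label{eq:relation}
\sum_{(p,q,r)}c_{pqr}\,T(\phi_p,\phi_q,\phi_r)=0
\end{equation}
for all orthogonal triples in $C_c^\infty((0,1))$. Orthogonality means that $\int\phi_pR'_{\phi_r}=0$ for $p\neq r$. So $T(\phi_p,\phi_q,\phi_r)$ is unchanged when a constant is added to $R_{\phi_q}$. It follows that $T$ is invariant under simultaneous translations of an orthogonal triple. It is also homogeneous under dilations. Thus \eqref{eq:relation} holds for all orthogonal triples in $C_c^\infty(\R)$. The form $T$ and the covariance are continuous on the Schwartz space. By approximation and the Gram--Schmidt procedure, \eqref{eq:relation} extends to orthogonal triples of Schwartz functions.

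Fix $\eta^0_1,\eta^0_2,\eta^0_3$ with sum zero, whose absolute values are distinct and nonzero. Let $\phi_j$ be complex Schwartz functions with $\hat\phi_j$ supported in a small neighborhood of $\eta^0_j$. The real and imaginary parts of different $\phi_j$ have disjoint spectra, hence are orthogonal. By trilinearity \eqref{eq:relation} applies, and
\[
T(\phi_p,\phi_q,\phi_r)=c'\int_{\{\eta_1+\eta_2+\eta_3=0\}}\frac{|\eta_p|^{2H-1}}{\eta_q}\prod_{j=1}^3|\eta_j|^{1-2H}\hat\phi_j(\eta_j)\,\dd\eta_1\dd\eta_2,
\]
with a complex constant $c'\ne0$. Shrinking the supports, we obtain
\[
\sum_{(p,q,r)}c_{pqr}\frac{|\eta^0_p|^{2H-1}}{\eta^0_q}=0 .
\]
Choose $\eta^0=(\ep,1,-1-\ep)$ with $0<\ep<1$. The four terms with $p\ne1$ extend to meromorphic functions of $\ep$ near $0$. Hence so does the sum of the two others, which is
\[
\ep^{2H-1}\Big(c_{123}-\frac{c_{132}}{1+\ep}\Big).
\]
Since $2H-1$ is not an integer, the expression in parentheses must vanish identically. Thus $c_{123}=c_{132}=0$. By symmetry all the $c_{pqr}$ vanish, and the proof is complete.
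\end{proof}

We end with two geometric consequences and a discussion of earlier work. The first consequence concerns equations without redundant noise, for which the case $H<1/2$ is rigid.

\begin{corollary}\label{cor:square}
Under the geometric assumptions of Theorem~\ref{thm}\emph{(iii)}, suppose that $b=\tilde b$, that $d=\tilde d$, and that $\si(z)$ is injective for all $z\in M$.

\noindent\emph{(1)} If $H>1/2$, then $P\sim\tilde P$ if and only if $\tilde\si=\si U$ on $M$ for a smooth function $U$ with values in the orthogonal group.

\noindent\emph{(2)} If $1/4<H<1/2$, then $P\sim\tilde P$ if and only if $\tilde\si=\si U$ on $M$ for a constant orthogonal matrix $U$. In that case $P=\tilde P$.
\end{corollary}

\begin{proof}
Since $\si$ is injective, (C1) means that $\tilde\si=\si U$ with $U=\si^+\tilde\si$ orthogonal. For $v\in E$ we then have $(\partial_v\tilde\si)\tilde\si^*-(\partial_v\si)\si^*=\si(\partial_vU)U^*\si^*$. So $\Gamma(z)=\tilde\Gamma(z)$ if and only if $\partial_vU(z)=0$ for all $v\in E_z$. By Chow's theorem, this holds at all points if and only if $U$ is constant. A constant orthogonal matrix preserves the law of $x$.
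\end{proof}

For example, let $M$ be a compact connected non-abelian matrix group. Let $(e_\alpha)$ be a basis of its Lie algebra which is orthonormal for an $\mathrm{Ad}$-invariant inner product. The fields $\si_\alpha(g)=ge_\alpha$ define the fBm on $M$ studied in \cite{BC}, and $\tilde\si_\alpha(g)=e_\alpha g$ define its right invariant version. Here $U(g)=\mathrm{Ad}(g^{-1})$, whose differential is nowhere zero. The two laws are thus equivalent for $H>1/2$. By Theorem~\ref{thm}(ii) they are mutually singular for $1/4<H<1/2$.

\begin{corollary}\label{cor:riemann}
Let $\Sigma$ be a compact Riemannian manifold of dimension $p$, isometrically embedded in $\R^d$. Let $\Pi(z)$ be the orthogonal projection onto $T_z\Sigma$. For every $H\in(1/4,1)$, the law of the solution of $\dd y=\Pi(y)\,\dd\bx$ is equivalent to the law of the Cartan development on $\Sigma$ of a $p$-dimensional fBm, started at the same point. In particular its equivalence class does not depend on the embedding.
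\end{corollary}

\begin{proof}
For $H=1/2$ the two laws are equal \cite{Hsu}. Otherwise, let $M$ be the orthonormal frame bundle. We view it as the set of pairs $(z,e)\in\Sigma\times\R^{d\times p}$ with $e^*e=\Id$ and $ee^*=\Pi(z)$. Let $\si_1,\dots,\si_p$ be the standard horizontal vector fields of the Levi-Civita connection. The development is the projection to $\Sigma$ of the solution of the system $(0,\si)$. The horizontal lifts of the columns of $\Pi$ form the matrix $\tilde\si=\si e^*$, so $y$ is the projection of the solution of the system $(0,\tilde\si)$. Both systems have rank $p$, and $\tilde a=\si e^*e\si^*=a$. Along a horizontal vector $v$, the columns of $\partial_ve$ are normal to $\Sigma$, that is $(\partial_ve)^*e=0$. Hence $(\partial_v\tilde\si)\tilde\si^*=(\partial_v\si)\si^*$, and Theorem~\ref{thm}(i) applies.
\end{proof}

\begin{remark}[A comparison with \cite{CL,ST}]
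Formula \eqref{eq:conversion} compares two integrals, and its last term involves $K$ at all pairs of points of the trajectory. Theorem~\ref{thm} determines how much of $K$ affects the null sets of the law. Only its values on the diagonal matter when $H>1/2$, and only these values and their first derivatives along $E$ matter when $1/4<H<1/2$. Our proof does not use \eqref{eq:conversion}, nor any Malliavin derivative of $y$. It shares with \cite{ST} the use of weighted sums in a fixed Wiener chaos.
\end{remark}

\begin{remark}[A comparison with \cite{Ch,ELL,vZ}]
Take $m=1$, $b=0$ and $\si(z)=(\cos z,\sin z)$. Then $K(z,z')=\cos(z-z')$, so $a=1$ and $\Gamma=0$. By Theorem~\ref{thm}(i), the solution is equivalent to a scalar fBm started at $o$, for all $H>1/4$. Locally the solution is an fBm plus a term of regularity $2H$ carried by the unobserved noise. The condition $2H-H>1/4$ is that of \cite{Ch,vZ}, although here the perturbation is neither Gaussian nor independent of the path. For $H=1/2$ the unobserved noise is filtered out exactly by means of the Le Jan--Watanabe connection \cite{ELL}. In that case the connection is an invariant of the stochastic flow, but not of the law of one trajectory. Lemma~\ref{lem:observe} shows that for $H<1/2$ one trajectory determines it in the directions of $E$, at every point it visits.
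\end{remark}

\begin{thebibliography}{99}

\bibitem{BC} F. Baudoin, L. Coutin: Self-similarity and fractional Brownian motions on Lie groups. {\it Electron. J. Probab.} {\bf 13} (2008), 1120--1139.

\bibitem{BN} F. Baudoin, D. Nualart: Equivalence of Volterra processes. {\it Stochastic Process. Appl.} {\bf 107} (2003), 327--350.

\bibitem{CHLT} T. Cass, M. Hairer, C. Litterer, S. Tindel: Smoothness of the density for solutions to Gaussian rough differential equations. {\it Ann. Probab.} {\bf 43} (2015), 188--239.

\bibitem{CL} T. Cass, N. Lim: A Stratonovich--Skorohod integral formula for Gaussian rough paths. {\it Ann. Probab.} {\bf 47} (2019), 1--60.

\bibitem{Ch} P. Cheridito: Mixed fractional Brownian motion. {\it Bernoulli} {\bf 7} (2001), 913--934.

\bibitem{CNW} J. M. Corcuera, D. Nualart, J. Woerner: Power variation of some integral fractional processes. {\it Bernoulli} {\bf 12} (2006), 713--735.

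\bibitem{CQ} L. Coutin, Z. Qian: Stochastic analysis, rough path analysis and fractional Brownian motions. {\it Probab. Theory Related Fields} {\bf 122} (2002), 108--140.

\bibitem{DU} L. Decreusefond, A. S. \"Ust\"unel: Stochastic analysis of the fractional Brownian motion. {\it Potential Anal.} {\bf 10} (1999), 177--214.

\bibitem{ELL} K. D. Elworthy, Y. Le Jan, X.-M. Li: {\it On the geometry of diffusion operators and stochastic flows.} Lecture Notes in Math. 1720, Springer (1999).

\bibitem{FV} P. Friz, N. Victoir: {\it Multidimensional stochastic processes as rough paths.} Cambridge University Press (2010).

\bibitem{FV11} P. Friz, N. Victoir: A note on higher dimensional $p$-variation. {\it Electron. J. Probab.} {\bf 16} (2011), 1880--1899.

\bibitem{GOT} X. Geng, C. Ouyang, S. Tindel: Precise local estimates for differential equations driven by fractional Brownian motion: hypoelliptic case. {\it Ann. Probab.} {\bf 50} (2022), 649--687.

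\bibitem{GRV} M. Gradinaru, F. Russo, P. Vallois: Generalized covariations, local time and Stratonovich It\^o's formula for fractional Brownian motion with Hurst index $H\ge1/4$. {\it Ann. Probab.} {\bf 31} (2003), 1772--1820.

\bibitem{Hsu} E. P. Hsu: {\it Stochastic analysis on manifolds.} American Mathematical Society (2002).

\bibitem{LW} Y. Le Jan, S. Watanabe: Stochastic flows of diffeomorphisms. In {\it Stochastic analysis (Katata/Kyoto, 1982)}, North-Holland (1984), 307--332.

\bibitem{LS} R. Liptser, A. Shiryaev: {\it Statistics of random processes I.} Second edition, Springer (2001).

\bibitem{LST} Y. Liu, Z. Selk, S. Tindel: Convergence of trapezoid rule to rough integrals. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 59} (2023), 1434--1462.

\bibitem{LT} Y. Liu, S. Tindel: First-order Euler scheme for SDEs driven by fractional Brownian motions: the rough case. {\it Ann. Appl. Probab.} {\bf 29} (2019), 758--826.

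\bibitem{LT2} Y. Liu, S. Tindel: Discrete rough paths and limit theorems. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 56} (2020), 1730--1774.

\bibitem{MVN} B. Mandelbrot, J. Van Ness: Fractional Brownian motions, fractional noises and applications. {\it SIAM Rev.} {\bf 10} (1968), 422--437.

\bibitem{No} I. Nourdin: Asymptotic behavior of weighted quadratic and cubic variations of fractional Brownian motion. {\it Ann. Probab.} {\bf 36} (2008), 2159--2175.

\bibitem{NO} D. Nualart, Y. Ouknine: Regularization of differential equations by fractional noise. {\it Stochastic Process. Appl.} {\bf 102} (2002), 103--116.

\bibitem{Po} J. Polchinski: Renormalization and effective Lagrangians. {\it Nuclear Phys. B} {\bf 231} (1984), 269--295.

\bibitem{ST} J. Song, S. Tindel: Skorohod and Stratonovich integrals for controlled processes. arXiv preprint (2021).

\bibitem{vZ} H. van Zanten: When is a linear combination of independent fBm's equivalent to a single fBm? {\it Stochastic Process. Appl.} {\bf 117} (2007), 57--70.

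\end{thebibliography}
\end{document}
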